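\documentclass[12pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rH}{\mathrm H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\ol}{\overline}
\newcommand{\bid}{\textstyle\bigcap}
\newcommand{\ext}{\textstyle\bigwedge}
\DeclareMathOperator{\Gal}{Gal}
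\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ES}{ES}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{The module of Euler systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all the Euler systems of a residually irreducible $p$-adic
representation, under a few explicit hypotheses: they form a free module of rank
one over the Iwasawa algebra. For an elliptic curve over $\Q$ and a good ordinary
prime $p\geq5$ with surjective residual representation, every Euler system is a
multiple of Kato's. The proof uses neither Kolyvagin's derivatives nor a Galois
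element whose fixed space is a line.
\end{abstract}
\def\abstractname{R\'esum\'e}
\begin{abstract}
Sous des hypoth\`eses explicites, les syst\`emes d'Euler d'une repr\'esentation
$p$-adique r\'esiduellement irr\'eductible forment un module libre de rang un sur
l'alg\`ebre d'Iwasawa. On en d\'eduit un analogue, pour les courbes elliptiques,
de la conjecture de Coleman sur les distributions circulaires.
\end{abstract}
\tableofcontents

\section{Notations and Introduction}

\subsection{Notations}
Throughout, $p$ is an odd prime, $\cO$ is the ring of integers of a finite extension
of $\Q_p$, and $k$ is its residue field.

\subsubsection{Galois representations}
Let $K$ be a number field. For a prime $v$ of $K$, we write $k_v$ for the residue
field, $I_v$ for the inertia group and $\Fr_v$ for an arithmetic Frobenius. Let
$\Sigma_p$ be the set of primes above $p$, and let $\Sigma\supset\Sigma_p$ be a finite
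set of primes.

Let $T$ be a free $\cO$-module of finite rank with a continuous action of $G_K$,
unramified outside $\Sigma$. Put $V=T[1/p]$ and $\ol T=T\otimes k$. The exponent $D$
denotes the linear dual twisted by the cyclotomic character, so that
$T^D=\Hom(T,\cO(1))$. We put
\[
r=[K:\Q]\rk T-\sum_{v\mid\infty}\rk\rH^0(K_v,T),
\]
and we assume that $r\geq1$.

\subsubsection{Iwasawa algebras}
Let $K_\infty$ be the cyclotomic $\Z_p$-extension of $K$, and let $K(\fq)$ be the
largest $p$-extension of $K$ in the ray class field modulo a prime $\fq$. We fix an
abelian pro-$p$ extension $\cK/K$ which is unramified at $\Sigma\setminus\Sigma_p$ and
contains $K_\infty$ and all the $K(\fq)$ with $\fq\notin\Sigma$.

Let $\cF$ be the set of finite extensions of $K_\infty$ in $\cK$. For $F\in\cF$, let
$\Sigma_F$ be the finite set of primes outside $\Sigma$ that ramify in $F/K$. The ring
$\Lambda_F=\cO[[\Gal(F/K)]]$ is local, reduced and Gorenstein, of dimension $2$.
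We put $\Lambda_\cK=\varprojlim_F\Lambda_F$.

Let $\bT_F=T\otimes_\cO\Lambda_F$, where $g\in G_K$ acts by $g\otimes[g]^{-1}$.
We write $\rH^i_\Iw(F,T)$ for $\rH^i(\cO_{K,\Sigma\cup\Sigma_F},\bT_F)$. The Euler
factor at $\fq\notin\Sigma\cup\Sigma_F$ is
\[
P_\fq={\det}_{\Lambda_F}\bigl(1-\Fr_\fq\mid\bT_F(-1)\bigr)\in\Lambda_F .
\]

\subsubsection{Exterior biduals}
For a module $M$ over a ring $R$, put $M^*=\Hom_R(M,R)$ and
$\bid^r_RM=(\ext^rM^*)^*$. The modules $\rH^1_\Iw(F,T)$ considered below are
reflexive, so $\bid^1$ does not change them. Corestriction on their exterior biduals
is recalled in \S\ref{ss:complex}.

\begin{defn}
An \emph{Euler system} is a family of elements
$c_F\in\bid^r_{\Lambda_F}\rH^1_\Iw(F,T)$, for $F\in\cF$, such that
\begin{equation}\label{eq:ES}
\cor_{F'/F}(c_{F'})=\Bigl(\prod_{\fq\in\Sigma_{F'}\setminus\Sigma_F}P_\fq\Bigr)c_F
\qquad\text{if }F\subset F'.
\end{equation}
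These families form a $\Lambda_\cK$-module $\ES(T)$.
\end{defn}
For $r=1$ this is the definition of Rubin \cite{Ru}, with the classes along the
cyclotomic tower grouped together. The use of exterior biduals for $r>1$ follows
Burns and Sano \cite{BS}.

\subsection{Introduction}
\subsubsection{Coleman's question for an elliptic curve}
Coleman conjectured that the norm relations of the numbers $1-\zeta$ essentially
characterise them: up to torsion, every circular distribution should be a multiple of
the cyclotomic one. We refer to \cite{BBDS} for the solution of this problem, and to
\cite{BDSS} for a conjectural extension to the multiplicative group over any number
field.

The same question can be asked of any Euler system. Let $E/\Q$ be an elliptic curve
with good reduction at $p$ and with $E[p]$ irreducible. Take $T=T_pE$, so that $r=1$.
Let $\Sigma$ consist of $p$ and the bad primes, and let $\cK$ be the maximal abelian
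pro-$p$ extension of $\Q$ unramified at the bad primes. From Siegel units, Kato
\cite{Kato} constructed an Euler system $z^{\mathrm{Kato}}\in\ES(T_pE)$. For every
number field $M\subset\cK$ and every character $\chi$ of $\Gal(M/\Q)$, its class
$z_M\in\rH^1(M,T_pE)$ satisfies
\[
\sum_{g\in\Gal(M/\Q)}\chi(g)\exp^*(gz_M)=\frac{L'(E,\chi,1)}{\Omega_E}\,\omega_E .
\]
Here $\omega_E$ is a N\'eron differential, $\Omega_E$ is its real period, and $L'$
denotes the $L$-function deprived of its Euler factors at $p$ and at the primes
ramified in $M$. For the integrality of this normalisation, see
\cite[Theorem 6.1]{Ka1}.

\begin{theo}\label{th:E}
Let $E$ and $p$ be as above.
\begin{itemize}
\item[(i)] The $\Lambda_\cK$-module $\ES(T_pE)$ is free of rank one.
\item[(ii)] It is generated by $z^{\mathrm{Kato}}$ if and only if Kato's main
conjecture holds for $E$ over $\Q_\infty$.
\item[(iii)] If $p\geq5$ is ordinary and $G_\Q\to\GL_2(\mathbb F_p)$ is surjective,
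then every Euler system for $T_pE$ equals $u\cdot z^{\mathrm{Kato}}$ for a unique
$u\in\Lambda_\cK$.
\end{itemize}
\end{theo}

\subsubsection{The structure theorem}
Theorem \ref{th:E} is a case of a result about general representations. Consider the
following hypotheses.
\begin{itemize}
\item[(H1)] $\ol T$ is absolutely irreducible.
\item[(H2)] There is $\sigma\in G_{K(\mu_{p^\infty})}$ such that $\sigma-1$ is
bijective on $\ol T$.
\item[(H3)] $\rH^0(F_w,V^D)=0$ for all $F\in\cF$ and all places $w\mid p$ of $F$.
\item[(H4)] If $r=1$, then no twist of $V$ by a continuous character
$\Gal(\cK/K)\to\ol\Q_p^\times$ has a non-zero equivariant \emph{symmetric} pairing
with values in $\ol\Q_p(1)$.
\item[(H5)] $\rH^2_\Iw(F,T)$ is a torsion $\Lambda_F$-module for all $F\in\cF$.
\end{itemize}
The last one is the weak Leopoldt conjecture, which Kato proved for modular forms.
\emph{We assume {\rm(H1)--(H4)} from now on.} Hypothesis (H5) is mentioned wherever
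it is used.

\begin{theo}\label{th:main}
Assume also {\rm(H5)}. Then $\ES(T)$ is a free $\Lambda_\cK$-module of rank one.
\end{theo}

The proof describes a generator. It goes through the following steps.

$\bullet$ The cohomology of $\bT_F$ is computed by a complex $C_F$, given by a single
matrix $\partial:\Lambda_F^{a+r}\to\Lambda_F^a$. The maximal minors of these matrices
form an Euler system (\S\ref{s:minors}). Over a Cohen--Macaulay ring, the vector of
maximal minors accounts for the whole bidual of the kernel as soon as the cokernel is
supported in codimension at least two.

$\bullet$ Over $\Lambda_F$ the cokernel may well be supported on a divisor. We
therefore add variables, using auxiliary primes $\fq$ whose Euler factors are
\emph{units}. A compactness argument deforms $\partial$ over
$\Lambda_F[[X_1,\dots,X_s]]$, and any Euler system deforms with it (\S\ref{ss:patch}).

$\bullet$ The derivative of the deformed matrix in the direction of $\fq$ is a cup
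product with a character ramified at $\fq$. We express it as a continuous function of
$\Fr_\fq$ (\S\ref{s:cup}).

$\bullet$ The second differences of this function are explicit, and they span a large
space of matrices (\S\ref{ss:forms}). For a good choice of primes, the deformed
cokernel is therefore supported in codimension at least two near a given height one
prime of $\Lambda_F$.

\subsubsection{The bound given by an Euler system}
Put $\Lambda=\Lambda_{K_\infty}$. The module $\rH^2(C_{K_\infty})$ is the one that
occurs in Kato's formulation of the main conjecture. We write $\car$ for the
characteristic ideal.

\begin{theo}\label{th:bound}
Let $c\in\ES(T)$ with $c_{K_\infty}\neq0$. Then $\rH^2(C_{K_\infty})$ is a torsion
$\Lambda$-module, and
\[
c_{K_\infty}\in\car\bigl(\rH^2(C_{K_\infty})\bigr)\cdot\bid^r_\Lambda\rH^1_\Iw(K_\infty,T).
\]
Under {\rm(H5)}, every element of the module on the right is the first term of an
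Euler system, and $c$ generates $\ES(T)$ if and only if $c_{K_\infty}$ generates this
module.
\end{theo}

No power of $p$ is lost in this divisibility.

\subsubsection{Overview of earlier work}
The method of Kolyvagin, as developed by Rubin \cite{Ru} and Mazur--Rubin \cite{MR},
bounds Selmer groups by means of derivative classes. In its integral form it requires
an element $\tau\in G_{K(\mu_{p^\infty})}$ such that $T/(\tau-1)T$ is free of rank one.
No such element exists for an elliptic curve whose residual image has order prime to
$p$, nor for the tensor product of the Tate modules of two elliptic curves. Hypothesis
(H2) replaces this requirement. It holds, for instance, if some element of
$G_{K(\mu_{p^\infty})}$ acts on $\ol T$ by $-1$.

The construction of Euler systems from determinants of cohomology is due to Burns and
Sano \cite{BS}, who call them basic. We reprove the form that we need in
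\S\ref{s:minors}. What has to be shown is that there are no others. Results in this
direction come from the equivariant theory of Kolyvagin systems, in work of
Burns--Sakamoto--Sano \cite{BSS}, Kataoka \cite{Ka2} and Bullach--Burns \cite{BB}.
The last of these is the closest to ours, and for an elliptic curve with large image
it comes near to Theorem \ref{th:E}. All of them use the element $\tau$. The
contribution here is the exact classification, in every rank and over every number
field, without that element.

Several ideas in the proof have precedents. The passage to a power series ring is the
patching of Taylor and Wiles \cite{TW}. Primes with invertible Euler factors are used
by Kriz and Nordentoft \cite{KN} to build horizontal $p$-adic $L$-functions. Gras
\cite{Gr} proposed to deduce the main conjecture for real abelian fields from
capitulation in extensions ramified at inert primes. Universal norms in exterior
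biduals are studied by Bullach and Daoud \cite{BD}. The pairing of \S\ref{s:cup} is a
tame version of the height defined by a Bockstein map in \cite{Ne}.

We do not treat residually reducible representations, nor the orthogonal case excluded
by (H4). We also prove no new main conjecture: Theorem \ref{th:E}(iii) uses the known
one \cite{SU,BCS}.

\section{The Euler system of minors}\label{s:minors}

\subsection{Maximal minors}
Let $R$ be a noetherian ring and let $\partial:R^{a+r}\to R^a$ be a linear map, with
rows $\phi_1,\dots,\phi_a$. Write $\iota_\phi$ for contraction with a linear form
$\phi$, and put
\begin{align*}
N(\partial)&=\{\gamma\in\ext^rR^{a+r}:\ \iota_{\phi_i}\gamma=0\text{ for }1\leq i\leq a\},\\
m(\partial)&=\iota_{\phi_1}\cdots\iota_{\phi_a}(e_1\wedge\dots\wedge e_{a+r})\in N(\partial).
\end{align*}
Up to sign, the coordinates of $m(\partial)$ are the $a\times a$ minors of $\partial$.
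Let $I(\partial)$ be the ideal that they generate. A ring homomorphism $R\to R'$ maps
$N(\partial)$ to $N(\partial\otimes R')$ and $m(\partial)$ to $m(\partial\otimes R')$.

\begin{lemma}\label{l:bidual}
If $R$ is reduced and Gorenstein, then $\bid^r_R\ker\partial=N(\partial)$.
\end{lemma}
\begin{proof}
Let $Q$ be the cokernel of the transpose of $\partial$. Then $\ker\partial=Q^*$ and
$N(\partial)=(\ext^rQ)^*$. The map $Q\to Q^{**}$ has kernel $\Ext^1(\coker\partial,R)$
and cokernel $\Ext^2(\coker\partial,R)$. As $R$ is Gorenstein, this map is bijective in
codimension $0$ and surjective in codimension $1$. The same is then true of its $r$-th
exterior power. Hence $(\ext^rQ^{**})^*\to(\ext^rQ)^*$ is bijective in codimension at
most $1$. Both modules are reflexive, so it is bijective.
\end{proof}

\begin{lemma}\label{l:hartogs}
If $R$ is Cohen--Macaulay and every prime containing $I(\partial)$ has height at least
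$2$, then $N(\partial)=R\cdot m(\partial)$.
\end{lemma}
\begin{proof}
Let $\Omega\subset\Spec R$ be the complement of the zero locus of $I(\partial)$.
Locally on $\Omega$, there is a basis in which the $\phi_i$ are the last $a$
coordinates. So $m(\partial)$ is a basis of $N(\partial)$ over $\Omega$. Given
$\gamma\in N(\partial)$, we can thus write $\gamma=u\,m(\partial)$ on $\Omega$, for a
regular function $u$ on $\Omega$. By the hypothesis, restriction identifies $R$ with
the ring of regular functions on $\Omega$. Hence $u\in R$, and the equality holds in
$\ext^rR^{a+r}$.
\end{proof}

\subsection{The complex $C_F$}\label{ss:complex}
Let $\cT=j_*T$ be the extension of $T$ to a constructible sheaf on
$\Spec\cO_K[1/p]$. Its stalk at $v$ is the free $\cO$-module $T^{I_v}$. For
$F\in\cF$, put
\[
U_F=\Spec\cO_K\setminus(\Sigma_p\cup\Sigma_F).
\]
The character $g\mapsto[g]^{-1}$, with values in $\Lambda_F^\times$, is unramified on
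$U_F$. Let $R$ be a finite local $\Lambda_F$-algebra. We write $\cT_R$ for the twist of
$\cT\otimes_\cO R$ by this character, and $\cT^D_R$ for the twist of
$j_*T^D\otimes_\cO R$ by its inverse. There is a pairing $\cT_R\times\cT_R^D\to R(1)$.

For a non-empty open subset $U\subset U_F$, put $C(U,R)=\RG(U,\cT_R)$. Since $\cT_R$
has free stalks and $p$ is odd, this complex is perfect and commutes with derived
extension of scalars in $R$. It is the Selmer complex with unramified conditions at
the points of $U$ and no condition elsewhere. See \cite{Ne} and \cite[Chapter II]{Mi}
for these facts and for the duality theorems used below. We put
$C_F=C(U_F,\Lambda_F)$.

\begin{lemma}\label{l:complex}
\begin{itemize}
\item[(1)] $C(U,R)$ is represented by a map $R^{a+r}\to R^a$, placed in degrees $1$
and $2$.
\item[(2)] For every $U$, we have $\rH^1(C(U,\Lambda_F))=\rH^1_\Iw(F,T)$.
\item[(3)] If $\fq\in U$ and $\fq\notin\Sigma$, the cone of
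$C(U,\Lambda_F)\to C(U\setminus\fq,\Lambda_F)$ is the complex
$1-\Fr_\fq:\bT_F(-1)\to\bT_F(-1)$, placed in degrees $1$ and $2$. Its determinant
$P_\fq$ is not a zero divisor.
\end{itemize}
\end{lemma}
\begin{proof}
By (H2), neither $\ol T$ nor $\ol T^D$ has non-zero $G_K$-invariants. With
Poitou--Tate duality, this shows that $C(U,k)$ has cohomology only in degrees $1$ and
$2$. Tate's Euler characteristic formula gives $\dim\rH^1-\dim\rH^2=r$, because the
local terms at primes not above $p$ have Euler characteristic zero. A minimal complex
of free modules representing $C(U,R)$ therefore has the shape stated in (1).

For any closed point $v\in U$, the cone of $C(U,\Lambda_F)\to C(U\setminus v,\Lambda_F)$
is given by the endomorphism $1-\Fr_v$ of $\rH^1(I_v,T)\otimes_\cO\Lambda_F$, in
degrees $1$ and $2$. This endomorphism is injective. Indeed, let $M$ be a finite
quotient of $\rH^1(I_v,T)$. A power of $\Fr_v$ acts trivially on $M$, and has infinite
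order in $\Gal(F/K)$, so it fixes no non-zero element of $M\otimes\Lambda_F$. We
conclude by passing to the limit over $M$. This proves (2). It also proves (3), since
$\rH^1(I_\fq,T)=T(-1)$.
\end{proof}

The same computation shows that $\rH^2(C_F)$ is a submodule of $\rH^2_\Iw(F,T)$.

Let $F\subset F'$, and let $\partial'$ represent $C_{F'}$. Then
$\partial'\otimes\Lambda_F$ represents $C(U_{F'},\Lambda_F)$. By Lemmas \ref{l:bidual}
and \ref{l:complex}(2), the map $N(\partial')\to N(\partial'\otimes\Lambda_F)$ is a map
\[
\cor_{F'/F}:\bid^r_{\Lambda_{F'}}\rH^1_\Iw(F',T)\longrightarrow\bid^r_{\Lambda_F}\rH^1_\Iw(F,T).
\]
This is the corestriction of \eqref{eq:ES}. For $r=1$ it is the usual one.

\subsection{Norm relations for the minors}
If $\partial$ represents $C_F$, put
\[
\cM_F=\Lambda_F\cdot m(\partial)\subset\bid^r_{\Lambda_F}\rH^1_\Iw(F,T).
\]
This does not depend on $\partial$: over a local ring, two representatives differ by
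changes of bases and by identity blocks.

\begin{prop}\label{p:basic}
\begin{itemize}
\item[(1)] If $F\subset F'$, then
$\cor_{F'/F}(\cM_{F'})=\bigl(\prod_{\fq\in\Sigma_{F'}\setminus\Sigma_F}P_\fq\bigr)\cM_F$.
\item[(2)] Under {\rm(H5)}, the Euler systems $c$ with $c_F\in\cM_F$ for all $F$ form
a free $\Lambda_\cK$-module of rank one. If $b$ is a generator, then $b_F$ is a basis of
$\cM_F$ for every $F$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{l:complex}(3), the complex $C(U_{F'},\Lambda_F)$ is represented by a
block matrix $\bigl(\begin{smallmatrix}\partial&*\\0&\delta\end{smallmatrix}\bigr)$,
where $\partial$ represents $C_F$ and $\delta$ is a square matrix of determinant
$\prod P_\fq$. Contracting first with the lower rows, we find that its vector of minors
is $\pm\det(\delta)\,m(\partial)$. This proves (1).

Under (H5), the map $\partial$ is surjective at each minimal prime of $\Lambda_F$, so
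$\cM_F$ is free of rank one. By (1), the maps
$(\prod P_\fq)^{-1}\cor_{F'/F}:\cM_{F'}\to\cM_F$ are well defined and surjective, and
they form a projective system. Any lift of a basis is a basis, because the rings are
local. Lifting along a cofinal sequence in $\cF$ gives (2).
\end{proof}

\section{Galois cohomology at a prime of height one}\label{s:coh}

Fix $F\in\cF$ and a prime $\fp$ of height one in $\Lambda_F$. Let $L$ be its residue
field. It is a local field, whose ring of integers $\cO_L$ is the normalisation of
$\Lambda_F/\fp$. Let $\varpi$ be a uniformiser. If $p\in\fp$, then
$\cO_L=k[[\Gal(K_\infty/K)]]$. Otherwise $L$ is a finite extension of $\Q_p$. Put
\[
W^\circ=\bT_F\otimes_{\Lambda_F}\cO_L,\qquad W=W^\circ\otimes_{\cO_L}L .
\]
By (H1), the representations $W$ and $W^D$ are absolutely irreducible.

\begin{defn}
The prime $\fp$ is \emph{primitive} if $p\in\fp$, or if for each $v\in\Sigma_F$ the
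inertia group at $v$ in $\Gal(F/K)$ has non-trivial image in $L^\times$.
\end{defn}
In this section and the next, $\fp$ is primitive.

\subsection{The spaces $Z$ and $Y$}
Choose a finite set $S\supset\Sigma\cup\Sigma_F$ with $\Pic\cO_{K,S}=0$, and let $G$ be
the Galois group of the maximal extension of $K$ unramified outside $S$ and infinity.
Put
\[
Z=\rH^1(U_F,\cT_{\cO_L})\otimes L,\qquad
Y=\rH^1_c(U_F,\cT^D_{\cO_L})\otimes L,\qquad h=\dim_LY .
\]

\begin{lemma}\label{l:ZY}
\begin{itemize}
\item[(1)] $Z$ is the space of classes in $\rH^1(G,W)$ that are unramified on $U_F$.
\item[(2)] $Y$ is the space of classes in $\rH^1(G,W^D)$ that are unramified on $U_F$
and trivial at $\Sigma_p\cup\Sigma_F$.
\item[(3)] The cup product identifies $Y$ with the dual of $\rH^2(C_F\otimes L)$, and
$\dim Z=h+r$.
\end{itemize}
\end{lemma}
\begin{proof}
After tensoring with $L$, our two sheaves have the same cohomology as $j_*W$ and
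$j_*W^D$. In characteristic $0$ they are equal to these sheaves. In characteristic $p$
their stalks at $\Sigma\setminus\Sigma_p$ may be smaller. But there the eigenvalues of
Frobenius are transcendental over $k$, so the quotients have no cohomology.

Next, $\rH^0(K_v,W^D)=0$ for $v\in\Sigma_p\cup\Sigma_F$. In characteristic $p$, an open
subgroup of $G_{K_v}$ acts on $W^D$ through a non-trivial character, since $v$ is
finitely decomposed in $K_\infty$. In characteristic $0$, we use (H3) if $v\mid p$, and
primitivity if $v\in\Sigma_F$.

Assertions (1) and (2) now follow from the localisation sequences. The unramified
conditions for $W$ and $W^D$ are exact annihilators of each other, so the first part of
(3) is Poitou--Tate duality. The second part follows from Lemma \ref{l:complex}(1).
\end{proof}

\subsection{Restriction to the subgroup $H$}
Let $K'=K(\mu_{p^\infty},(\cO_{K,S}^\times)^{1/p^\infty})$. It is a pro-$p$ extension
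of $K(\mu_{p^\infty})$. Replace the element $\sigma$ of (H2) by its prime-to-$p$ part
in the procyclic group that it generates. This does not change its eigenvalues on
$\ol T$, and now $\sigma$ fixes $K'$. The operator $\sigma-1$ is bijective on $W^\circ$
and on $(W^\circ)^D$.

Let $H\subset G$ be the subgroup of elements that fix $K'$ and act trivially on $W$. It
also acts trivially on $W^D$ and on $\ol T$.

\begin{lemma}\label{l:res}
The restriction maps $\rH^1(G,W)\to\Hom(H,W)$ and $\rH^1(G,W^D)\to\Hom(H,W^D)$ are
injective.
\end{lemma}
\begin{proof}
The two cases are symmetric, so we treat $W$. Let $H_0\supset H$ be the kernel of the
action of $G$ on $W$ and on $\mu_{p^\infty}$. By Kummer theory, $G$ acts on $H_0/H$
through the cyclotomic character. So $\sigma$ acts trivially on $H_0/H$, and
$\Hom_G(H_0/H,W)=0$. It remains to show that $\rH^1(G/H_0,W)=0$.

In characteristic $p$, take an element which is trivial on $\ol T$ and on $\mu_p$, and
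non-trivial in $\Gal(K_\infty/K)$. It is central in $G/H_0$, and it acts on $W$ by a
scalar different from $1$. The cohomology therefore vanishes.

In characteristic $0$, the group $G/H_0$ is a $p$-adic Lie group with the faithful
semisimple representation $W\oplus\Q_p(1)$. Its Lie algebra $\mathfrak g$ is thus
reductive, and $\rH^1(G/H_0,W)=\rH^1(\mathfrak g,W)^G$ by Lazard \cite{La}. If
$W^{\mathfrak g}=0$, this group is zero by \cite[Theorem 10]{HS}. Otherwise
$W^{\mathfrak g}=W$, by irreducibility. Then $\mathfrak g=\Q_p$ with trivial action of
$G$, and $\rH^1(\mathfrak g,W)^G=W^G=0$.
\end{proof}

\begin{coro}\label{c:span}
The maps $z\mapsto z(x)$, for $x\in H$, span $\Hom_L(Z,W)$ over $L$. If
$W\not\simeq W^D$, the pairs $\bigl(z\mapsto z(x),\ y\mapsto y(x)\bigr)$ span
$\Hom_L(Z,W)\oplus\Hom_L(Y,W^D)$.
\end{coro}
\begin{proof}
The spans are stable under $G$, because $z(gxg^{-1})=gz(x)$. By absolute
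irreducibility, the first one is $W\otimes Z_1$ for a subspace $Z_1\subset Z^*$. A class
killed by $Z_1$ vanishes on $H$, so $Z_1=Z^*$ by Lemma \ref{l:res}. The same holds for
$Y$. If $W\not\simeq W^D$, a submodule of the direct sum is the sum of its two
projections.
\end{proof}

\subsection{The bilinear forms $B(g)$}\label{ss:forms}
We begin with a remark on the sheaf $A(1)$, where $A$ is a finite abelian $p$-group.

\begin{lemma}\label{l:boundary}
Let $S'\supset S$ be finite, and let $U$ be an open subset of $\Spec\cO_K[1/p]$ that
contains $U'=\Spec\cO_{K,S'}$. The maps
\[
\bigoplus_{v\in S'}\rH^1(K_v,A(1))\longrightarrow\rH^2_c(U',A(1))\longrightarrow\rH^2_c(U,A(1))
\]
are surjective. In particular, the map $\rH^2_c(U,A(1))\to\rH^2(U',A(1))$ is zero.
\end{lemma}
\begin{proof}
Since $\Pic U'=0$, the Hasse principle for the Brauer group shows that $\rH^2(U',A(1))$
injects into $\bigoplus_{v\in S'}\rH^2(K_v,A(1))$. This gives the first surjectivity.
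The second holds because finite fields have cohomological dimension $1$.
\end{proof}

Choose a basis $z_1,\dots,z_{h+r}$ of $Z$ in $\rH^1(U_F,\cT_{\cO_L})$, and a basis
$y_1,\dots,y_h$ of $Y$ in $\rH^1_c(U_F,\cT^D_{\cO_L})$. We use the same letters for
cocycles on $G$ that represent their restrictions. We also fix a generator of $\Z_p(1)$.

Let $z$ and $y$ be elements of these two bases. By Lemma \ref{l:boundary} and a passage
to the limit, $z\cup y$ is zero in $\rH^2(G,\cO_L(1))$. So there is a continuous map
$t:G\to\cO_L(1)$ with $dt=z\cup y$, that is,
\begin{equation}\label{eq:t}
g\,t(g')-t(gg')+t(g)=\langle z(g),g\,y(g')\rangle .
\end{equation}
On the open set of $g\in G$ such that $g-1$ is bijective on $(W^\circ)^D$, define the
continuous function
\begin{equation}\label{eq:B}
B(g)(z,y)=t(g)+\langle z(g),\,g(g-1)^{-1}y(g)\rangle\in\cO_L .
\end{equation}
We extend $B(g)$ from the two bases to an $L$-bilinear form on $Z\times Y$. Let $\cB$
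be the $L$-vector space spanned by the forms $B(x\sigma)$, for $x\in H$.

\begin{prop}\label{p:codim}
Suppose that $h\geq1$. In the affine space attached to $\cB$, the forms of rank less
than $h$ make up a closed subset of codimension at least $2$.
\end{prop}
\begin{proof}
Put $\theta=(\sigma-1)^{-1}$, so that $\sigma\theta=1+\theta$. On $H$ the cocycles $z$
and $y$ are homomorphisms. For $x,x_1,x_2\in H$, formula \eqref{eq:t} gives
\begin{align*}
t(x\sigma)&=t(x)+t(\sigma)-\langle z(x),y(\sigma)\rangle,\\
t(x_1x_2)&=t(x_1)+t(x_2)-\langle z(x_1),y(x_2)\rangle .
\end{align*}
We also have $z(x\sigma)=z(x)+z(\sigma)$, and the same for $y$. Hence $B(x\sigma)(z,y)$
is the sum of $t(x)+\langle z(x),\sigma\theta y(x)\rangle$, of a homomorphism in $x$,
and of a constant. The element
$B(x_1x_2\sigma)-B(x_1\sigma)-B(x_2\sigma)+B(\sigma)$ of $\cB$ is therefore the form
\begin{equation}\label{eq:second}
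(z,y)\longmapsto\langle z(x_1),\theta\,y(x_2)\rangle+\langle z(x_2),\sigma\theta\,y(x_1)\rangle .
\end{equation}
This expression is bilinear in the evaluation at $x_1$ and the evaluation at $x_2$. So
we stay in $\cB$ if we replace these by arbitrary elements of the span described in
Corollary \ref{c:span}.

$\bullet$ Suppose that $W\not\simeq W^D$. Take the pairs $(\zeta,0)$ and $(0,\eta)$,
with $\zeta\in\Hom(Z,W)$ and $\eta\in\Hom(Y,W^D)$. We obtain the form
$\langle\zeta(z),\theta\eta(y)\rangle$. So $\cB$ contains all the bilinear forms on
$Z\times Y$.

$\bullet$ Suppose that $W\simeq W^D$. Then $L$ has characteristic $0$: in
characteristic $p$, the central element in the proof of Lemma \ref{l:res} acts on $W$
and on $W^D$ by mutually inverse transcendental scalars. Identify $W$ with $W^D$. By
Schur's lemma $\langle w,w'\rangle=\epsilon\langle w',w\rangle$ with $\epsilon=\pm1$,
and $Y\subset Z$ by Lemma \ref{l:ZY}. The adjoint of $\theta$ is
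$(\sigma^{-1}-1)^{-1}=-\sigma\theta$. Replace the evaluation at $x_i$ by
$z\mapsto\lambda_i(z)w_i$, with $\lambda_i\in Z^*$ and $w_i\in W$. Then
\eqref{eq:second} becomes
\[
\langle w_1,\theta w_2\rangle\,\bigl(\lambda_1(z)\lambda_2(y)-\epsilon\,\lambda_2(z)\lambda_1(y)\bigr).
\]
If $\epsilon=-1$, the space $\cB$ thus contains the restrictions to $Z\times Y$ of all
symmetric forms on $Z$. If $\epsilon=1$, it contains the restrictions of all
alternating forms, and in this case $r\geq2$ by (H4).

Now extend scalars to $\ol L$, and let $y\neq0$ be an element of $Y\otimes\ol L$. The
linear map $\beta\mapsto\beta(\cdot,y)$ on $\cB\otimes\ol L$ has rank at least $h+r-1$
in the alternating case, and rank $h+r$ in the other cases. So its rank is always at
least $h+1$. The variety of pairs $([y],\beta)$ with $\beta(\cdot,y)=0$ therefore has
dimension at most
\[
(h-1)+\dim\cB-(h+1)=\dim\cB-2 .
\]
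Its projection to $\cB$ is the set of forms of rank less than $h$.
\end{proof}

\section{Cup product with a tame character}\label{s:cup}

Let $n\geq1$ and $A=\cO_L/\varpi^n$. This ring is killed by $p^n$. We say that a prime
$\fq\notin S$ is \emph{$n$-admissible} if it splits completely in
$K(\mu_{p^n},(\cO_{K,S}^\times)^{1/p^n})$ and if $\Fr_\fq-1$ is bijective on $\ol T$.

Let $\fq$ be such a prime. Since $\Pic\cO_{K,S}=0$, the quotient of the ray class group
modulo $\fq$ by the classes of the primes of $S$ is $k_\fq^\times/\cO_{K,S}^\times$. This
is a cyclic group of order divisible by $p^n$. So there is a surjective character
\[
\psi:\Gal(K(\fq)/K)\longrightarrow\Z/p^n
\]
which is totally ramified at $\fq$ and trivial on the decomposition groups of the primes
of $S$.

As $N\fq\equiv1\bmod p$, the Euler factor $P_\fq$ is a unit of $\Lambda_F$. By Lemma
\ref{l:complex}(3), restriction identifies $C(U_F,A)$ with $C(U_F\setminus\fq,A)$. For
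$z\in\rH^1(U_F,\cT_A)$, we may therefore view $\psi\cup z$ in $\rH^2(U_F,\cT_A)$ and pair
it with $\rH^1_c(U_F,\cT_A^D)$.

\begin{prop}\label{p:cup}
There is $e\in(\Z/p^n)^\times$ such that, for all $z$ and $y$ in the chosen bases,
\[
\langle\psi\cup z,y\rangle=e\cdot B(\Fr_\fq)(z,y)\quad\text{in }A .
\]
\end{prop}
\begin{proof}
Put $U=U_F\setminus\fq$, $S'=S\cup\{\fq\}$ and $U'=\Spec\cO_{K,S'}$. The operator
$\Fr_\fq-1$ is bijective on the stalk of $\cT_A^D$ at $\fq$, so $y$ lifts uniquely to
$\tilde y\in\rH^1_c(U,\cT_A^D)$. Put $\xi=z\cup\tilde y\in\rH^2_c(U,A(1))$. Then
\[
\langle\psi\cup z,y\rangle=\tr(\psi\cup\xi),
\]
where $\tr:\rH^3_c(U,A(1))\to A$ is the trace map.

By Lemma \ref{l:boundary}, $\xi$ is the image of a family $(\alpha_v)_{v\in S'}$ with
$\alpha_v\in\rH^1(K_v,A(1))$. Since $\psi$ is locally trivial at $S$,
\begin{equation}\label{eq:inv}
\tr(\psi\cup\xi)=\pm\sum_{v\in S'}\inv_v(\psi\cup\alpha_v)=\pm\inv_\fq(\psi\cup\alpha_\fq).
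\end{equation}
For the same reason, and by the reciprocity law, the last term does not change if we
add to $\alpha_\fq$ the localisation of a class in $\rH^1(U',A(1))$.

It is thus enough to find $\alpha_\fq$ modulo such classes. Consider the relative
cohomology of the pair $(U',\Spec K_\fq)$, which sits in the exact sequence
\[
\rH^1(U',A(1))\longrightarrow\rH^1(K_\fq,A(1))\longrightarrow\rH^2(U',\Spec K_\fq;A(1)).
\]
Restrict $\xi$ to $U'$ and forget the supports at all places other than $\fq$. The
classes $\alpha_v$ with $v\in S$ then disappear, so the resulting relative class is the
image of $\alpha_\fq$.

We compute this relative class with Galois cochains. A relative cocycle is a pair
$(f,f')$, where $f$ is a global cocycle and $f'$ is a cochain on $G_{K_\fq}$ whose
coboundary is the restriction of $f$. The cocycle $y$ is unramified at $\fq$, so
$\tilde y$ gives the pair $(y,\eta)$ with $\eta=(\Fr_\fq-1)^{-1}y(\Fr_\fq)$. Since
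$d(z\cup\eta)=-z\cup y$ on $G_{K_\fq}$, the class $\xi$ gives $(z\cup y,-z\cup\eta)$.
Subtracting the coboundary $(dt,t)$, we see that we may take
\[
\alpha_\fq=\pm(t+z\cup\eta)|_{G_{K_\fq}} .
\]
This cocycle is unramified, because $t$ and $z$ are defined on $G$. By \eqref{eq:B}, its
value at $\Fr_\fq$ is $\pm B(\Fr_\fq)(z,y)$.

Finally, $\psi$ is totally ramified at $\fq$. By local class field theory, there is a
unit $e'$ of $\Z/p^n$ such that $\inv_\fq(\psi\cup\alpha)=e'\alpha(\Fr_\fq)$ for all
unramified classes $\alpha$. The proposition follows from \eqref{eq:inv}.
\end{proof}

\section{The structure of the module of Euler systems}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:bound}}
\subsubsection{Reduction to a local statement}
Both theorems follow from the next proposition, which does not use (H5).

\begin{prop}\label{p:local}
Let $c\in\ES(T)$ and $F\in\cF$, and let $\fp$ be a prime of height one in $\Lambda_F$.
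Then the image of $c_F$ in the localisation at $\fp$ lies in $(\cM_F)_\fp$.
\end{prop}

Let us first deduce Theorem \ref{th:main}. Let $b$ be as in Proposition
\ref{p:basic}(2). By (H5) and Lemma \ref{l:hartogs}, applied to the total ring of
fractions of $\Lambda_F$, we can write $c_F=u_Fb_F$ with $u_F$ in that ring.
Proposition \ref{p:local} says that $u_F$ is regular at every prime of height one. Since
$\Lambda_F$ is Cohen--Macaulay, $u_F\in\Lambda_F$. So $c_F\in\cM_F$ for all $F$, and
Proposition \ref{p:basic}(2) gives $\ES(T)=\Lambda_\cK\cdot b$.

For Theorem \ref{th:bound}, take $F=K_\infty$, and let $\partial$ represent
$C_{K_\infty}$. The ring $\Lambda$ is regular. If $c_{K_\infty}\neq0$, the proposition
shows that $m(\partial)\neq0$, so $\rH^2(C_{K_\infty})=\coker\partial$ is torsion.
Whenever this module is torsion, $N(\partial)$ is reflexive of rank one, hence free.
Putting $\partial$ in diagonal form at each prime of height one, we then find
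\begin{equation}\label{eq:char}
\cM_{K_\infty}=\car\bigl(\rH^2(C_{K_\infty})\bigr)\cdot\bid^r_\Lambda\rH^1_\Iw(K_\infty,T).
\end{equation}
As above, $c_{K_\infty}\in\cM_{K_\infty}$. Under (H5), this module is generated by
$b_{K_\infty}$. The remaining assertions follow, since $\Lambda_\cK\to\Lambda$ is a
surjection of local rings.

We turn to Proposition \ref{p:local}. \emph{We may assume that $\fp$ is primitive.}
Indeed, suppose that $p\notin\fp$. Let $\Delta\subset\Gal(F/K_\infty)$ be the subgroup
generated by those inertia groups at primes of $\Sigma_F$ that have trivial image in
$L^\times$, and let $F_0$ be its fixed field. The order of $\Delta$ is invertible at
$\fp$. So $\fp$ comes from a prime $\fp_0$ of $\Lambda_{F_0}$ with the same local ring,
and $\cor_{F/F_0}$ becomes an isomorphism after localisation. The prime $\fp_0$ is
primitive. By \eqref{eq:ES} and Proposition \ref{p:basic}(1), the statement for
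$(F_0,\fp_0)$ implies the statement for $(F,\fp)$.

From now on we use the notation of \S\ref{s:coh}. Fix a minimal representative
$\partial:\Lambda_F^{a+r}\to\Lambda_F^a$ of $C_F$. By Lemma \ref{l:ZY}, the kernel of
$\partial\otimes L$ is $Z$ and its cokernel is $Y^*$. If $h=0$, then $\partial$ is
surjective at $\fp$, and Lemma \ref{l:hartogs} concludes. So we assume that $h\geq1$.

\subsubsection{Construction of a matrix over a power series ring}\label{ss:patch}
Choose $g_1,\dots,g_s\in H\sigma$ such that the forms $B(g_i)$ span $\cB$, and put
\[
\cS=\Lambda_F[[X_1,\dots,X_s]],\qquad
J_n=\bigl((1+X_i)^{p^n}-1\bigr)_{1\leq i\leq s}.
\]
We write $(X)$ for the ideal generated by the $X_i$.

Each $g_i$ fixes $K'$ and acts on $\ol T$ as $\sigma$. By Chebotarev's theorem, for each
$n$ there are distinct primes $\fq_{1,n},\dots,\fq_{s,n}$ outside $S$, with Frobenius
elements as close to $g_1,\dots,g_s$ as we wish. We take them so close that the
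$\fq_{i,n}$ are $n$-admissible and
\begin{equation}\label{eq:close}
B(\Fr_{\fq_{i,n}})(z,y)\equiv B(g_i)(z,y)\bmod\varpi^n
\end{equation}
for all $z$ and $y$ in the chosen bases.

Let $\psi_{i,n}$ be a character attached to $\fq_{i,n}$ as in \S\ref{s:cup}. Let
$F_n\in\cF$ be the compositum of $F$ and of the fields cut out by the $\psi_{i,n}$.
Looking at inertia groups, we see that
\[
\Gal(F_n/K)=\Gal(F/K)\times(\Z/p^n)^s,\qquad\Lambda_{F_n}=\cS/J_n .
\]

The Euler factors at the $\fq_{i,n}$ are units. By Lemma \ref{l:complex}(3), the
reduction of $C_{F_n}$ modulo $(X)$ is therefore identified with $C_F$. A minimal
representative of $C_{F_n}$ reduces to a minimal representative of $C_F$, and a
quasi-isomorphism between minimal complexes is an isomorphism. After lifting bases, we
may thus represent $C_{F_n}$ by a matrix
\[
\partial_n:(\cS/J_n)^{a+r}\to(\cS/J_n)^a,\qquad\partial_n\equiv\partial\bmod(X),
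\]
in a way compatible with this identification. Put
\[
\gamma_n=\Bigl(\prod_{i=1}^sP_{\fq_{i,n}}\Bigr)^{-1}c_{F_n}\in N(\partial_n),
\]
where the Euler factors are taken in $\Lambda_F^\times$. By \eqref{eq:ES}, we have
$\gamma_n\equiv c_F\bmod(X)$.

Lift the entries of $\partial_n$ and the coordinates of $\gamma_n$ to $\cS$ in any way.
The ring $\cS$ is compact, and the ideals $J_n$ tend to zero. Along a subsequence, we
obtain limits
\begin{equation}\label{eq:limit}
\partial_\infty:\cS^{a+r}\to\cS^a,\qquad\gamma_\infty\in N(\partial_\infty),
\end{equation}
which reduce to $\partial$ and to $c_F$ modulo $(X)$.

\subsubsection{Passage to the tangent space}
Write $\partial_\infty\equiv\partial+\sum_iX_i\partial^{(i)}\bmod(X)^2$.

\begin{lemma}\label{l:tangent}
The bilinear form $(z,y)\mapsto\langle\partial^{(i)}z,y\rangle$ on $Z\times Y$ equals
$e_iB(g_i)$, for some $e_i\in\Z_p^\times$.
\end{lemma}
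\begin{proof}
Let $\partial_n^{(i)}$ be the coefficient of $X_i$ in our lift of $\partial_n$, and let
$A=\cO_L/\varpi^n$. Extend scalars along the map
$\cS/J_n\to A[\varepsilon]/(\varepsilon^2)$ that sends $X_i$ to $\varepsilon$ and the
other variables to $0$. The resulting sheaf is the deformation of $\cT_A$ by the
character $1-\varepsilon\psi_{i,n}$. It is an extension of $\cT_A$ by itself, and its
connecting map $\rH^1\to\rH^2$ is the cup product with $\psi_{i,n}$, up to sign. On the
complex given by $\partial_n$, this connecting map is induced by $\partial_n^{(i)}$.

By Proposition \ref{p:cup} and \eqref{eq:close}, there is therefore
$e_{i,n}\in\Z_p^\times$ such that
\[
\langle\partial_n^{(i)}z,y\rangle\equiv e_{i,n}\,B(g_i)(z,y)\bmod\varpi^n
\]
for all $z$ and $y$ in the chosen bases. We pass to the limit along a subsequence on
which $e_{i,n}$ converges.
\end{proof}

Let $R$ be the localisation of $\cS$ at the prime $\fp\cS+(X)$. It is a Cohen--Macaulay
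local ring of dimension $s+1$, and $R/(X)=(\Lambda_F)_\fp$.

\begin{lemma}\label{l:height}
The ideal $I(\partial_\infty)R$ has height at least $2$.
\end{lemma}
\begin{proof}
The ring $\ol R=R/\fp R$ is the localisation of $(\Lambda_F/\fp)[[X_1,\dots,X_s]]$ at
$(X)$. It is a regular local $L$-algebra, with graded ring $L[X_1,\dots,X_s]$.

The matrix $\partial\otimes L$ has rank $a-h$. Row and column operations over $\ol R$
turn $\partial_\infty$ into the direct sum of an identity block of size $a-h$ and of an
$h\times(h+r)$ matrix $M$ with entries in $(X)$. The linear part of $M$ is the map
induced by $\sum X_i\partial^{(i)}$ from the kernel of $\partial\otimes L$ to its
cokernel. By Lemma \ref{l:tangent}, it is
\[
M_1=\sum_{i=1}^se_iX_i\,B(g_i).
\]

The ideal $I(\partial_\infty)\ol R$ is generated by the $h\times h$ minors of $M$. So
its ideal of initial forms contains the $h\times h$ minors of $M_1$. Now $M_1$ defines a
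surjective linear map from affine $s$-space to $\cB$. By Proposition \ref{p:codim}, the
common zeros of these minors have dimension at most $s-2$. Hence
$\dim\ol R/I(\partial_\infty)\ol R\leq s-2$.

Since $(\Lambda_F)_\fp$ has dimension $1$, it follows that
$\dim R/I(\partial_\infty)R\leq s-1$. This proves the lemma, because $R$ is
Cohen--Macaulay of dimension $s+1$.
\end{proof}

\subsubsection{Descent from $\cS$ to $\Lambda_F$}
By \eqref{eq:limit} and Lemmas \ref{l:height} and \ref{l:hartogs}, there is $u\in R$
such that $\gamma_\infty=u\cdot m(\partial_\infty)$. Reducing modulo $(X)$, we get
\[
c_F=\ol u\cdot m(\partial),\qquad\ol u\in(\Lambda_F)_\fp .
\]
This proves Proposition \ref{p:local}, and with it Theorems \ref{th:main} and
\ref{th:bound}.\qed

\subsection{The case of an elliptic curve}
We now prove Theorem \ref{th:E}. Here $K=\Q$, and $T=T_pE$ is isomorphic to $T^D$ by the
Weil pairing. We first check the hypotheses.

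$\bullet$ The representation $E[p]$ is odd and irreducible, and $p$ is odd. So it is
absolutely irreducible, which is (H1).

$\bullet$ The image of $G_{\Q(\mu_{p^\infty})}$ in $\GL_2(\mathbb F_p)$ has determinant
$1$. If (H2) failed, this image would consist of unipotent elements. It would then be a
normal $p$-subgroup of the image of $G_\Q$, hence trivial by irreducibility. The image
of $G_\Q$ would be abelian, contrary to (H1).

$\bullet$ By a theorem of Imai \cite{Im}, an abelian variety with good reduction over a
finite extension $M$ of $\Q_p$ has finite torsion over $M(\mu_{p^\infty})$. This gives
(H3).

$\bullet$ Suppose that $V\otimes\chi$ has a non-zero equivariant pairing with values in
$\ol\Q_p(1)$. Then $V\otimes\chi\simeq V\otimes\chi^{-1}$, and determinants give
$\chi^4=1$. As $\Gal(\cK/\Q)$ is a pro-$p$ group, $\chi=1$. By Schur's lemma the pairing
is a multiple of the Weil pairing, which is alternating. This gives (H4).

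$\bullet$ Kato proved that the second cyclotomic Iwasawa cohomology module of a newform
is torsion \cite[Theorem 12.4]{Kato}. Applied to the twists of the newform of $E$ by
Dirichlet characters, this gives (H5).

Part (i) now follows from Theorem \ref{th:main}. Over $\Q_\infty$, Kato's main
conjecture \cite[Conjecture 12.10]{Kato} is the equality
\[
\car\bigl(\rH^1_\Iw(\Q_\infty,T)/\Lambda z^{\mathrm{Kato}}_{\Q_\infty}\bigr)
=\car\bigl(\rH^2(C_{\Q_\infty})\bigr).
\]
By \eqref{eq:char}, it says that $z^{\mathrm{Kato}}_{\Q_\infty}$ generates
$\cM_{\Q_\infty}$. So (ii) follows from Theorem \ref{th:bound}.

At a good ordinary prime, this equality is equivalent to Mazur's main conjecture
\cite[\S17.13]{Kato}. The latter holds integrally when $p\geq5$ and the residual
representation is surjective. This is due to Kato \cite{Kato} and Skinner--Urban
\cite{SU} under a ramification hypothesis, which was removed by
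Burungale--Castella--Skinner \cite[Theorem 1.1.2]{BCS}. Part (iii) follows.\qed

\end{document}
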